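\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}

\title{Spectral sets without periodic spectra\\ in dimensions three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We disprove the periodic spectrum conjecture, the spectral counterpart of
the periodic tiling conjecture, in every dimension $d\ge3$. More precisely,
we construct a finite union of axis-parallel boxes $\Omega\subset\R^d$ such
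that $L^2(\Omega)$ has an orthogonal basis of exponentials, but no such basis
has a frequency set invariant under a full-rank lattice. One spectrum of
$\Omega$ consists of two cosets of each of two incommensurable lattices.
The main tool is a coordinate elimination result, which projects any periodic
spectrum of $\Omega$ to a common spectrum of several four-point sets. It rests
on a comparison of Gram matrices, resembling one in the work of Tan and Zhang on
cyclic groups of square-free order. All spectra of bounded sets are periodic in
dimension one, so only dimension two remains open.
\end{abstract}

\noindent\emph{Keywords:} spectral sets, periodic spectra, periodic tiling
conjecture, Gram matrices, incommensurable lattices.

\noindent\emph{2020 MSC:} Primary 42B10; Secondary 52C22, 52C23.

\section{Introduction}

The periodic spectrum problem asks whether a domain with an orthogonal basis
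of exponentials always has one whose frequencies repeat periodically.
Write $e(t)=e^{2\pi it}$. A set $\Lambda\subset\R^d$ is a \emph{spectrum} of
a bounded measurable set $\Omega\subset\R^d$ of positive measure if the
functions $x\mapsto e(\lambda\cdot x)$, $\lambda\in\Lambda$, form an
orthogonal basis of $L^2(\Omega)$. In that case $\Omega$ is \emph{spectral}.
We call $\Lambda$ \emph{periodic} if $\Lambda+L=\Lambda$ for some lattice $L$.
Throughout, lattices have full rank.

Fuglede~\cite{Fuglede} showed that a fundamental domain of a lattice has the
dual lattice as a spectrum, and he conjectured that the spectral sets are
exactly the translational tiles. Tao~\cite{Tao} found the first spectral set
that does not tile, and Kolountzakis and Matolcsi~\cite{KM} found the first
tile without a spectrum. A recent preprint of Zhang~\cite{ZhangPlane} refutes
both implications in the plane. The spectral sets in these papers are lifted
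from finite abelian groups, and they have periodic spectra.

\subsection{The periodic conjectures}

The \emph{periodic tiling conjecture} states that a bounded set which tiles
$\R^d$ by translations also tiles it periodically; see Lagarias and
Wang~\cite{LW}, who proved it on the line. Bhattacharya~\cite{Bhattacharya}
proved its discrete version in $\Z^2$. Greenfeld and Tao~\cite{GT} disproved
both versions in sufficiently high dimension, and Greenfeld and
Kolountzakis~\cite{GK} obtained connected counterexamples. A recent
preprint~\cite{OpenAI} gives a counterexample in dimension three.

Its counterpart for spectra, which we call the \emph{periodic spectrum
conjecture}, is the statement
\[
 \Omega\subset\R^d\text{ is spectral}
 \quad\Longrightarrow\quad
 \Omega\text{ has a periodic spectrum}.
\]
Only one periodic spectrum is required. Indeed, the spectra of the unit cube
are its tiling sets~\cite{IP,LRW}, and for $d\ge2$ many of these are not
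periodic.

In dimension one more is true: every spectrum is periodic. This was proved by
Bose and Madan~\cite{BM} for finite unions of intervals, and by Iosevich and
Kolountzakis~\cite{IK} for all bounded measurable sets. A preprint of Fu and
Song~\cite{FS} adds that normalized spectra on the line are rational. The
conjecture also holds for convex bodies in every dimension. A spectral convex
body tiles, by Lev and Matolcsi~\cite{LM}, so it tiles by a
lattice~\cite{McMullen} and has a lattice spectrum. To our knowledge, no
counterexample has been known in any dimension.

\subsection{Unions of boxes}

We work with finite unions of axis-parallel boxes. For boxes with rational
vertices the conjecture is true. Kolountzakis and Matolcsi~\cite{KM} showed
that, for finite $A\subset\Z^d$, the set $A+[0,1)^d$ is spectral if and only
if $A$ is spectral in $\Z^d$, and a spectrum of $A$ lifts to a
$\Z^d$-periodic spectrum of $A+[0,1)^d$. In particular, thickening an aperiodic
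tile of $\Z^d$ by a unit cube never gives a counterexample for spectra.

Irrational vertices allow a different kind of aperiodicity, namely a finite
union of cosets of incommensurable lattices. Such unions are familiar from
multiple tilings by polygons and polytopes~\cite{KolPoly,GKRS}. It is easy for
one of them to be a spectrum, since the cube already has spectra of this form.
The difficulty is to exclude all periodic spectra at the same time.

\subsection{Main result}

Let $\mathbf e_1,\ldots,\mathbf e_d$ be the standard basis of $\R^d$, where
$d\ge3$, and identify $\R^2$ with the span of $\mathbf e_1,\mathbf e_2$.
Put $\alpha=1/\sqrt2$, and let $T$ be the shear
$T\xi=\xi+\alpha\xi_1\mathbf e_3$. Define
\begin{equation}\label{eq:spectrum}
 \Lambda_1=\bigl\{(0,0),(\tfrac14,\tfrac34)\bigr\}+\Z^d,
 \qquad
 \Lambda_2=T\Bigl(\bigl\{(\tfrac12,\tfrac14),(\tfrac34,\tfrac12)\bigr\}
 +\Z^d\Bigr).
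\end{equation}

\begin{theorem}\label{thm:main}
For every $d\ge3$ there is a finite union of axis-parallel boxes
$\Omega\subset\R^d$, of measure $4$, with the following properties:
\begin{enumerate}[label=\textup{(\arabic*)},leftmargin=2.3em]
\item $\Lambda_1\cup\Lambda_2$ is a spectrum of $\Omega$;
\item no spectrum of $\Omega$ is periodic.
\end{enumerate}
\end{theorem}

Thus the periodic spectrum conjecture fails in all dimensions $d\ge3$, and it
fails for polyhedral sets. The construction is explicit and does not use the
counterexamples to the periodic tiling conjecture. We do not settle the case
$d=2$.

\subsection{Proof strategy}

Our argument has parallels with the proof by Tan and Zhang~\cite{TZ} of Fuglede's
conjecture for cyclic groups of square-free order. They split a character
matrix according to one prime coordinate and compare coefficients to show
that the Gram matrices of the pieces have equal off-diagonal blocks.
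A $P$-adic argument then makes these blocks vanish, and the coordinate can
be deleted. We work in two directions, deleting coordinates and inserting one.

In the forward direction, we start from four unit cubes and modify them by
small exchanges of mass. Coefficient comparison shows that, on a periodic
spectrum, the removed and inserted parts of each exchange have the same Gram
matrix (Theorem~\ref{thm:rigidity}). All coordinates but two can then be
deleted, leaving a four-point spectrum (Corollary~\ref{cor:eliminate}).
The $P$-adic step of~\cite{TZ} is not needed here. The Gram matrices are
separated by a dimension count over $\Q$ instead.

In the reverse direction, a Gram matrix with vanishing off-diagonal blocks
lets us insert a coordinate with a different slope on each group of
frequencies (Lemma~\ref{lem:insert}). We arrange that every possible
four-point spectrum contains one pair that needs the slope $0$ and another
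that needs the slope $\alpha$. The set~\eqref{eq:spectrum} meets both
demands, whereas a periodic set cannot
(Proposition~\ref{prop:aperiodic}).

Several auxiliary ideas come from earlier work. Passing from a polyhedral set
to a measure on its boundary is standard; see~\cite{KolPoly,BM}. Assembling
several finite sets into one, so as to impose a common spectrum or a common
tiling set, appears in~\cite{KM,FMM,GT}. Changing the phases of separate
column groups independently is the mechanism of Di\c t\u a's families of
complex Hadamard matrices~\cite{Dita}.

\section{Coordinate elimination}\label{sec:elimination}

For a finitely supported measure $\nu$ on $\R^d$, put
$\widehat\nu(\xi)=\sum_a\nu(a)e(-\xi\cdot a)$, and use the same sign
convention for Fourier transforms of functions. Let $\delta_S$ be the counting
measure of a finite set $S$. Given a frequency set $\Lambda$, the \emph{Gram
matrix} of $S$ is
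\[
 G_S=\bigl(\widehat\delta_S(\lambda-\lambda')\bigr)_{\lambda,\lambda'\in\Lambda}
    =W_S^*W_S,
 \qquad W_S=\bigl(e(\lambda\cdot a)\bigr)_{a\in S,\ \lambda\in\Lambda}.
\]
Hence $G_S=G_{S'}$ exactly when $\widehat\delta_S-\widehat\delta_{S'}$
vanishes on $\Lambda-\Lambda$. The dual of a lattice $L$ is
$L^*=\{x:x\cdot L\subseteq\Z\}$.

We begin with the coefficient comparison. Independence of characters plays a
role like that of the cyclotomic independence in~\cite[Lemma~2.1]{TZ}.

\begin{lemma}[Coefficient comparison]\label{lem:coefficients}
Let $\kappa$ be a finitely supported measure on $\R^d$, let $L$ be a lattice,
and suppose that $\widehat\kappa$ vanishes on $h+L$. If $Z\subseteq\R^d$ is a
union of cosets of $L^*$, then
\[
 \sum_{c\in Z}\kappa(c)e(-h\cdot c)=0.
\]
\end{lemma}
\begin{proof}
Let $c_1+L^*,\ldots,c_p+L^*$ be the distinct cosets that meet the support of
$\kappa$, and put $\gamma_j=\sum_{c\in c_j+L^*}\kappa(c)e(-h\cdot c)$.
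For $\ell\in L$,
\[
 0=\widehat\kappa(h+\ell)=\sum_{j=1}^p\gamma_j\,e(-\ell\cdot c_j).
\]
The functions $\ell\mapsto e(-\ell\cdot c_j)$ are distinct characters of $L$,
so they are linearly independent. Therefore every $\gamma_j$ is zero.
\end{proof}

We will have no control over the lattice $L$. The next lemma shows that a
single lattice can link only a bounded number of generic cubes.
Put $K=\Q+\Q\alpha$ and $\mathbf u=(1,\ldots,1)$.

\begin{lemma}[Isolated corners]\label{lem:isolated}
Let $1,\alpha,t_1,\ldots,t_R$ be linearly independent over $\Q$, and let
\[
 \mathcal C=\{0\}\cup\{t_r\varepsilon:1\le r\le R,\ \varepsilon\in\{1,2\}^d\}.
\]
Let $H\subset\R^d$ be a $\Q$-subspace of dimension at most $d$. For all but at
most $2d$ indices $r$, the only element of $\mathcal C$ in the coset
$t_r\mathbf u+H+K^d$ is $t_r\mathbf u$.
\end{lemma}
\begin{proof}
The sum $V=\bigoplus_rt_r\Q^d$ is direct and meets $K^d$ only in $0$.
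Thus $V\cap(H+K^d)$ embeds in $(H+K^d)/K^d$ and has dimension at most $d$
over $\Q$.

For each exceptional index $r$, choose
$z_r\in\mathcal C\setminus\{t_r\mathbf u\}$ such that
$w_r=t_r\mathbf u-z_r$ lies in $H+K^d$. The vector $w_r\in V$ has a nonzero
component in $t_r\Q^d$ and in at most one other summand. Some $d$ or fewer of
the vectors $w_r$ span all the others, and together they involve at most $2d$
summands. Each exceptional index belongs to one of these summands.
\end{proof}

Write $I=[0,1)^d$. Let $F\subset\Z^d$ be finite, and let
$\nu_1,\ldots,\nu_q$ be finitely supported real measures on $K^d$, which we
call \emph{exchanges}. Consider cubes
\begin{equation}\label{eq:cubes}
 E_r=c_r+[t_r,2t_r)^d\qquad(1\le r\le R),
\end{equation}
where $c_r\in\Q^d$, $t_r>0$, and $1,\alpha,t_1,\ldots,t_R$ are linearly
independent over $\Q$. Give each cube a label $k(r)\in\{1,\ldots,q\}$, using
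every label at least $2d+1$ times. In the next two statements, $\Omega$ is a
set of positive measure such that
\begin{equation}\label{eq:exchange}
 \one_\Omega=\delta_F*\one_I+\sum_{r=1}^R\nu_{k(r)}*\one_{E_r}.
\end{equation}

\begin{theorem}[Gram-matrix rigidity]\label{thm:rigidity}
If $\Lambda$ is a periodic spectrum of $\Omega$, then each $\widehat\nu_k$
vanishes on $\Lambda-\Lambda$. In particular, if
$\nu_k=\delta_S-\delta_{S'}$, then $G_S=G_{S'}$.
\end{theorem}
\begin{proof}
The corner measure of a cube $E=x+[0,t)^d$ is
\[
 \kappa_E=\sum_{\varepsilon\in\{0,1\}^d}
 (-1)^{\varepsilon_1+\cdots+\varepsilon_d}\,\delta_{x+t\varepsilon}.
\]
It satisfies
$\widehat\kappa_E(\xi)=(2\pi i)^d\xi_1\cdots\xi_d\,\widehat{\one}_E(\xi)$.
Put
\begin{equation}\label{eq:corner}
 \kappa=\delta_F*\kappa_I+\sum_{r=1}^R\nu_{k(r)}*\kappa_{E_r}.
\end{equation}
By~\eqref{eq:exchange},
\[
 \widehat\kappa(\xi)=(2\pi i)^d\xi_1\cdots\xi_d\,\widehat{\one}_\Omega(\xi).
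\]
Orthogonality gives $\widehat{\one}_\Omega=0$ on
$(\Lambda-\Lambda)\setminus\{0\}$, and the factor $\xi_1\cdots\xi_d$ vanishes
at the origin. Hence $\widehat\kappa$ vanishes on all of $\Lambda-\Lambda$.

Let $L$ be a lattice with $\Lambda+L=\Lambda$, and let $H$ be the $\Q$-span
of $L^*$. It has dimension $d$ over $\Q$. Fix a label $k$. Since $k$ is used
more than $2d$ times, some index $r$ with $k(r)=k$ satisfies the conclusion
of Lemma~\ref{lem:isolated}. Set
\[
 Z=t_r\mathbf u+H+K^d,
\]
which is a union of cosets of $L^*$.

The atoms of $\delta_F*\kappa_I$ lie in $K^d$. The corners of a cube $E_{r'}$
are the points $c_{r'}+t_{r'}\varepsilon$ with $\varepsilon\in\{1,2\}^d$, and
the atoms that such a corner contributes to~\eqref{eq:corner} lie in
$t_{r'}\varepsilon+K^d$. By the choice of $r$, only the lowest corner of $E_r$
contributes atoms in $Z$. The restriction of $\kappa$ to $Z$ is therefore
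$\nu_k*\delta_{c_r+t_r\mathbf u}$.

If $h\in\Lambda-\Lambda$, then $h+L\subseteq\Lambda-\Lambda$, so
Lemma~\ref{lem:coefficients} yields
\[
 e\bigl(-h\cdot(c_r+t_r\mathbf u)\bigr)\,\widehat\nu_k(h)=0.
\]
Thus $\widehat\nu_k(h)=0$.
\end{proof}

A set $Y\subset(\R/\Z)^2$ is a spectrum of a finite set $S\subset\Z^2$ if
$|Y|=|S|$ and $\widehat\delta_S$ vanishes on $(Y-Y)\setminus\{0\}$.

\begin{corollary}[Coordinate elimination]\label{cor:eliminate}
Suppose that $F\subset\Z^2$, that $F+E\subseteq\Omega$ for some
$E\subseteq I$ of positive measure, and that
$\delta_{F+\mathbf e_1}-\delta_F$ and $\delta_{F+\mathbf e_2}-\delta_F$ are
among the exchanges. Let $\Lambda$ be a periodic spectrum of $\Omega$, and put
\[
 Y=\{(\lambda_1,\lambda_2)\bmod\Z^2:\lambda\in\Lambda\}.
\]
Then $Y$ is a spectrum of $F$, and of every $S\subset\Z^2$ for which
$\delta_S-\delta_F$ is among the exchanges.
\end{corollary}
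\begin{proof}
For $h\in\Lambda-\Lambda$, Theorem~\ref{thm:rigidity} gives
\[
 \bigl(e(-h_j)-1\bigr)\widehat\delta_F(h)=0\qquad(j=1,2).
\]
Hence $\widehat\delta_F$ vanishes on $(Y-Y)\setminus\{0\}$. The vectors
$(e(y\cdot a))_{a\in F}$, $y\in Y$, are then pairwise orthogonal, and
$|Y|\le|F|$.

Suppose that $|Y|<|F|$. There are complex numbers $\beta_a$, not all zero,
with $\sum_{a\in F}\beta_ae(-y\cdot a)=0$ for every $y\in Y$. The sets $a+E$
are disjoint, so $f=\sum_{a\in F}\beta_a\one_{a+E}$ is a nonzero element of
$L^2(\Omega)$. For every $\lambda\in\Lambda$,
\[
 \widehat f(\lambda)
 =\widehat{\one}_E(\lambda)\sum_{a\in F}\beta_ae(-\lambda\cdot a)=0.
\]
This contradicts completeness. Thus $Y$ is a spectrum of $F$. If
$\delta_S-\delta_F$ is an exchange, then $G_S=G_F$ by
Theorem~\ref{thm:rigidity}. The diagonal entries give $|S|=|F|$, and the
remaining entries show that $Y$ is a spectrum of $S$.
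\end{proof}

The last lemma of this section supplies exchanges that respect two different
slopes at once.

\begin{lemma}[Coordinate insertion]\label{lem:insert}
Let $\Lambda=\Lambda'\sqcup\Lambda''$, and let $B$ be a finite set whose Gram
matrix is block diagonal for this partition. If
$a\cdot(\Lambda'-\Lambda')\subseteq\Z$ and
$b\cdot(\Lambda''-\Lambda'')\subseteq\Z$, then
\[
 G_B+G_{B+a+b}=G_{B+a}+G_{B+b}.
\]
\end{lemma}
\begin{proof}
Put $h=\lambda-\lambda'$. The $(\lambda,\lambda')$ entry of the difference of
the two sides is
\[
 \widehat\delta_B(h)\bigl(1-e(-h\cdot a)\bigr)\bigl(1-e(-h\cdot b)\bigr).
\]
The first factor vanishes in the off-diagonal blocks, the second in the block
of $\Lambda'$, and the third in the block of $\Lambda''$.
\end{proof}

\section{Proof of the main theorem}\label{sec:mainproof}

We first construct $\Omega$. In $\Z^2$, take
\[
 B=\{(0,0),(2,2)\},\qquad F=B\cup(B+2\mathbf e_2),
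\]
and
\[
 F_1=\{0,1,2,3\}\times\{0\},\quad F_2=\{0\}\times\{0,1,2,3\},\quad
 F_3=F+\mathbf e_1,\quad F_4=F+\mathbf e_2.
\]
For $\xi\in\R^d$, write $n(\xi)=(n_1,n_2)=(4\xi_1,4\xi_2)$. Factoring the
Fourier transforms gives
\begin{equation}\label{eq:zeros}
\begin{aligned}
 \widehat\delta_B(\xi)=0&\iff n_1+n_2\in1+2\Z,\\
 \widehat\delta_F(\xi)=0&\iff n_1+n_2\in1+2\Z\ \text{ or }\ n_2\in1+2\Z,\\
 \widehat\delta_{F_j}(\xi)=0&\iff n_j\in\Z\setminus4\Z\qquad(j=1,2).
\end{aligned}
\end{equation}
For $s\in\{0,1\}$, put
\[
 a_s=s(\mathbf e_1+\mathbf e_2)+\mathbf e_3,\qquad
 b_s=s(\mathbf e_1-\mathbf e_2)-\alpha\mathbf e_1+\mathbf e_3,\qquad
 v_s=-s(\mathbf e_1-\mathbf e_2)-\mathbf e_3.
\]
We use the six exchanges
\begin{equation}\label{eq:six}
\begin{aligned}
 \nu_k&=\delta_{F_k}-\delta_F&&(1\le k\le4),\\
 \nu_{5+s}&=\delta_{B+v_s}*(\delta_0-\delta_{a_s})*(\delta_0-\delta_{b_s})
 &&(s=0,1).
\end{aligned}
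\end{equation}
Since $v_s+a_s=2s\mathbf e_2$ and $v_s+b_s=-\alpha\mathbf e_1$, we have
\begin{equation}\label{eq:expanded}
 \nu_{5+s}=\bigl(\delta_{B+v_s}-\delta_{B+2s\mathbf e_2}\bigr)
 +\bigl(\delta_{B+a_s}-\delta_B\bigr)*\delta_{-\alpha\mathbf e_1}.
\end{equation}

Choose $R=6(2d+1)$ pairwise disjoint cubes of the form~\eqref{eq:cubes} inside
$(\frac34,1)^d$. This is possible by taking distinct rational points $c_r$ in
that open cube and sufficiently small numbers $t_r$ with the required
independence. Give each of the six labels to $2d+1$ cubes. The translates
$E_r-\alpha\mathbf e_1$ lie in $(0,\frac13)\times(\frac34,1)^{d-1}$. Thus the
cubes and their translates are pairwise disjoint subsets of $I$.

For $x\in I$, define $S(x)\subset\Z^d$ by
\[
 S(x)=\begin{cases}
 F_k,&x\in E_r,\ k(r)=k\le4,\\
 \bigl(F\setminus(B+2s\mathbf e_2)\bigr)\cup(B+v_s),
   &x\in E_r,\ k(r)=5+s,\\
 (F\setminus B)\cup(B+a_s),
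   &x\in E_r-\alpha\mathbf e_1,\ k(r)=5+s,\\
 F,&\text{otherwise}.
 \end{cases}
\]
The third coordinates of $v_s$ and $a_s$ are $-1$ and $1$, so every $S(x)$ has
four elements. Finally, set
\begin{equation}\label{eq:omega}
 \Omega=\{x+z:x\in I,\ z\in S(x)\}.
\end{equation}
This is a finite union of half-open axis-parallel boxes, of measure $4$.
By~\eqref{eq:six} and~\eqref{eq:expanded}, it satisfies~\eqref{eq:exchange}.

\begin{proposition}[Absence of periodic spectra]\label{prop:aperiodic}
The set $\Omega$ in~\eqref{eq:omega} has no periodic spectrum.
\end{proposition}
\begin{proof}
Suppose that $\Lambda$ is a spectrum and that $\Lambda+L=\Lambda$ for a lattice
$L$. After a translation, we may assume that $0\in\Lambda$.
Corollary~\ref{cor:eliminate} applies with
$E=(\frac13,\frac34)\times[0,1)^{d-1}$. It shows that the projection $Y$ of
$\Lambda$ is a four-point spectrum of each of $F$, $F_1$ and $F_2$.

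By~\eqref{eq:zeros}, we have $n(\lambda)\in\Z^2$ for all $\lambda\in\Lambda$,
and the set
\[
 X=\{n(\lambda)\bmod4:\lambda\in\Lambda\}\subset(\Z/4\Z)^2
\]
has the following properties. It has four elements, one of which is $(0,0)$.
Distinct elements differ in both coordinates, because of $F_1$ and $F_2$.
No two elements differ by $(2,2)$, because of $F$.

Each residue therefore occurs exactly once in each coordinate, and
$(2,2)\notin X$. It follows that
\[
 X=\{(0,0),\ (2,\tau),\ (\sigma,2),\ (-\sigma,-\tau)\}
 \qquad\text{with }\sigma,\tau\in\{1,-1\}.
\]
Modulo $4$, the first and last elements differ by $(\sigma,\tau)$, and the
middle two differ by $(\sigma-2,2-\tau)\equiv(-\sigma,\tau)$. One of these
differences is $\pm(1,-1)$ and the other is $\pm(1,1)$. Hence there are
$h',h''\in\Lambda-\Lambda$ with
\begin{equation}\label{eq:two-types}
 n(h')\equiv(1,-1),\qquad n(h'')\equiv(1,1)\pmod4.
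\end{equation}

We now use the last two exchanges. Let $h\in\Lambda-\Lambda$ satisfy
$n(h)\equiv(1,\pm1)\pmod4$. Then $\widehat\delta_B(h)\ne0$, so
Theorem~\ref{thm:rigidity} and~\eqref{eq:six} give
\begin{equation}\label{eq:alternative}
 e(h\cdot a_s)=1\quad\text{or}\quad e(h\cdot b_s)=1
 \qquad\text{for each }s\in\{0,1\}.
\end{equation}
If $n(h)\equiv(1,-1)$, then
\[
 e(h\cdot a_s)=e(h_3),\qquad e(h\cdot b_s)=(-1)^se(h_3-\alpha h_1).
\]
The second quantity cannot equal $1$ for both values of $s$,
so~\eqref{eq:alternative} forces $h_3\in\Z$. If $n(h)\equiv(1,1)$, then
\[
 e(h\cdot a_s)=(-1)^se(h_3),\qquad e(h\cdot b_s)=e(h_3-\alpha h_1),
\]
and the same reasoning forces $h_3-\alpha h_1\in\Z$.

Let $\ell\in L$. Since $\ell\in\Lambda$, we have $n(\ell)\in\Z^2$. Thus
$h'+4\ell$ and $h''+4\ell$ belong to $\Lambda-\Lambda$ and satisfy the same
congruences~\eqref{eq:two-types} as $h'$ and $h''$. Applying the previous
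paragraph to these four vectors and subtracting, we obtain
\[
 4\ell_3\in\Z,\qquad 4\ell_3-4\alpha\ell_1\in\Z.
\]
Both $4\ell_1$ and $4\alpha\ell_1$ are therefore integers. As $\alpha$ is
irrational, $\ell_1=0$. So $L$ lies in a hyperplane, which is impossible for a
lattice of full rank.
\end{proof}

To prove that $\Omega$ is spectral, we use a completeness criterion based on
density. It is a form of the packing argument of
Kolountzakis~\cite{KolPack}. We include a proof because our frequency set is
not periodic.

\begin{lemma}[Completeness from density]\label{lem:complete}
Let $\Lambda\subset\R^d$ be a disjoint union of $m$ cosets of lattices of
covolume one, and let $\Omega$ be a bounded measurable set of measure $m$.
If the exponentials with frequencies in $\Lambda$ are pairwise orthogonal in
$L^2(\Omega)$, then $\Lambda$ is a spectrum of $\Omega$.
\end{lemma}
\begin{proof}
The function $g=|\widehat{\one}_\Omega|^2$ is integrable. Its Fourier
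transform $\widehat g(x)=|\Omega\cap(\Omega+x)|$ has compact support, and
$\widehat g(0)=m$. The periodization of $g$ along a coset of a lattice $L$ of
covolume one has Fourier coefficients of modulus $\widehat g(x)$, $x\in L^*$.
It thus agrees almost everywhere with a trigonometric polynomial with constant
term $m$. Summing over the $m$ cosets, we find that
\[
 \psi(\xi)=m^2-\sum_{\lambda\in\Lambda}g(\xi-\lambda)
\]
agrees almost everywhere with a finite sum of exponentials whose constant term
is zero.

Bessel's inequality for $x\mapsto e(\xi\cdot x)$ gives $\psi\ge0$. Taking
means over large cubes, we see that the mean of $\psi^2$ is at most
$\|\psi\|_\infty$ times the mean of $\psi$, and hence is zero. The mean of
$\psi^2$ is the sum of the squared moduli of the coefficients, so $\psi=0$
almost everywhere.

Consequently, for almost every $\xi$, equality holds in Bessel's inequality,
and $e(\xi\cdot x)$ lies in the closed span of the given exponentials.
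A function in $L^2(\Omega)$ orthogonal to that span has a Fourier transform
that vanishes almost everywhere, so it is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Omega$ as in~\eqref{eq:omega}. Assertion \textup{(2)} is
Proposition~\ref{prop:aperiodic}.

For \textup{(1)}, let $\Lambda=\Lambda_1\cup\Lambda_2$. This is a disjoint
union of four cosets of $\Z^d$ and $T\Z^d$, on which $n$ takes the values
$(0,0)$, $(1,3)$, $(2,1)$ and $(3,2)$ modulo $4$. Let $h=\lambda-\lambda'$
with $\lambda,\lambda'\in\Lambda$. Modulo $4$,
\begin{equation}\label{eq:classes}
 n(h)\in\begin{cases}
 \{(0,0),\pm(1,-1)\},&\lambda,\lambda'\in\Lambda_1,\\
 \{(0,0),\pm(1,1)\},&\lambda,\lambda'\in\Lambda_2,\\
 \{\pm(2,1),\pm(1,2)\},&\text{otherwise}.
 \end{cases}
\end{equation}

If $n(h)\not\equiv(0,0)$, then~\eqref{eq:zeros} shows that
$\widehat\delta_F$ and all four $\widehat\delta_{F_k}$ vanish at $h$.
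If $n(h)\equiv(0,0)$, then all five take the value $4$ at $h$. In the latter
case $h$ belongs to $\Z^d$ or $T\Z^d$. Every nonzero vector in these lattices
has a nonzero integer coordinate, so $\widehat{\one}_I(h)=0$ unless $h=0$.
We conclude that $\widehat\nu_1,\ldots,\widehat\nu_4$ vanish on
$\Lambda-\Lambda$, and that $\widehat\delta_F\,\widehat{\one}_I$ vanishes on
$(\Lambda-\Lambda)\setminus\{0\}$.

In the last line of~\eqref{eq:classes}, the sum $n_1+n_2$ is odd. Hence the
Gram matrix of $B$, and so that of $B+v_s$, is block diagonal for the partition
$\Lambda_1\sqcup\Lambda_2$. Moreover,
\[
\begin{aligned}
 h\cdot a_s&=\frac{s(n_1+n_2)}4+h_3\in\Z&&(h\in\Lambda_1-\Lambda_1),\\
 h\cdot b_s&=\frac{s(n_1-n_2)}4+h_3-\alpha h_1\in\Z&&(h\in\Lambda_2-\Lambda_2).
\end{aligned}
\]
Lemma~\ref{lem:insert}, applied to $B+v_s$, shows that $\widehat\nu_5$ and
$\widehat\nu_6$ vanish on $\Lambda-\Lambda$.

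By~\eqref{eq:exchange},
\[
 \widehat{\one}_\Omega=\widehat\delta_F\,\widehat{\one}_I
 +\sum_{r=1}^R\widehat\nu_{k(r)}\,\widehat{\one}_{E_r},
\]
and every term vanishes on $(\Lambda-\Lambda)\setminus\{0\}$. The exponentials
with frequencies in $\Lambda$ are therefore orthogonal on $\Omega$. The
lattices $\Z^d$ and $T\Z^d$ have covolume one and $|\Omega|=4$, so
Lemma~\ref{lem:complete} shows that $\Lambda$ is a spectrum.
\end{proof}

\begin{remark}\label{rem:plane}
Two coordinates are used to produce the two kinds of differences
in~\eqref{eq:two-types}, and a third carries the slopes. In particular, no
subgroup is a common spectrum of $F$, $F_1$ and $F_2$. In a cyclic group of
square-free order, by contrast, all spectral sets of a given size have the
same subgroup as a spectrum~\cite[Theorem~1.1]{TZ}. We do not know whether a
bounded spectral set in $\R^2$ must have a periodic spectrum.
\end{remark}

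\end{document}
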